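\documentclass[reqno]{amsart}
\usepackage{amssymb}

\renewcommand{\thesubsection}{\arabic{section}\Alph{subsection}}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\newtheorem{assumps}[equation]{Assumptions}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ints}{\mathcal{O}}
\newcommand{\aG}{\mathbf{G}}
\newcommand{\aH}{\mathbf{H}}
\newcommand{\aL}{\mathbf{L}}
\newcommand{\aP}{\mathbf{P}}
\newcommand{\aS}{\mathbf{S}}
\newcommand{\aU}{\mathbf{U}}
\newcommand{\aZ}{\mathbf{Z}}
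\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\res}[1]{\mathbf{R}_{#1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}}
\newcommand{\case}[2]{\medskip\noindent\emph{Case #1. #2}}

\begin{document}

\title[Hilbert's tenth problem for lattices]
{Hilbert's tenth problem for nonuniform lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We answer three questions about equations in a nonuniform, irreducible
lattice~$\Gamma$ of higher real rank:
\begin{enumerate}
\item[(A)] Can an algorithm tell whether a system of equations has a solution
in~$\Gamma$?
\item[(B)] Which subsets of $\Gamma^n$ can be defined by equations?
\item[(C)] Can the matrix entries of an element of~$\Gamma$ be recovered by
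equations that use only the group law?
\end{enumerate}
There is no such algorithm; and (if the center is trivial) every recursively
enumerable set can be defined, and the entries can be recovered. Each answer
implies the one before it, so the work goes into~(C), which is a problem about
isotropic algebraic $\QQ$-groups. The deductions are collected in
\S\ref{justify}.

\subsection{Systems of equations}\label{EqSubsec}

\begin{defn}
An \emph{equation} over a finitely generated group~$\Gamma$ has the form $w=1$,
where $w$ is a word in some variables and some elements of~$\Gamma$. The
\emph{Diophantine problem} for~$\Gamma$ is to decide whether a given finite
system of equations has a solution in~$\Gamma$.
\end{defn}

The problem is decidable for free groups \cite{Makanin} and for torsion-free
hyperbolic groups \cite{RipsSela}. Cusps do no harm in real hyperbolic geometry:

\begin{fact}[Dahmani \cite{Dahmani}]\label{DahmaniFact}
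The Diophantine problem is decidable for any torsion-free group that is
hyperbolic relative to virtually abelian subgroups. In particular, it is
decidable for torsion-free lattices of isometries of real hyperbolic space.
\end{fact}

In this paper, a \emph{nonuniform lattice of higher rank} is an irreducible,
noncocompact lattice in a connected, semisimple, linear Lie group that has no
compact factors and has real rank $\ge2$.

\begin{thm}\label{H10Thm}
The Diophantine problem is undecidable for every nonuniform lattice of higher
rank.
\end{thm}

This settles the problem for all torsion-free, irreducible, nonuniform lattices:

\begin{cor}\label{ClassifyCor}
Let\/ $\Gamma$ be a torsion-free, irreducible, nonuniform lattice in a connected,
semisimple, linear Lie group~$G$ with no compact factors. The Diophantine problem
for\/~$\Gamma$ is decidable if and only if $G$ is locally isomorphic to\/
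$\mathrm{SO}(n,1)$, for some $n\ge2$.
\end{cor}

\begin{rem}
The Diophantine problem has been related to Hilbert's tenth problem over the ring
of coefficients for classical matrix groups of size $\ge3$ by A.\,Myasnikov and
M.\,Sohrabi \cite{MS}, for Chevalley groups of rank $\ge2$ by E.\,Bunina,
A.\,Myasnikov and E.\,Plotkin \cite{BMP}, and for many reductive groups of
isotropic rank $\ge2$ by E.\,Voronetsky \cite{Voronetsky}. These results, like
those for nilpotent and polycyclic groups \cite{DLS,GMO}, obtain multiplication
from commutators. When $\Gamma$ has a nonabelian unipotent subgroup, we prove
Theorem~\ref{H10Thm} by the same method. It does not apply to the other lattices,
such as the Hilbert modular groups $\SL_2(\ints_K)$, or
$\mathrm{SO}(f;\ZZ)$ for a rational quadratic form~$f$ of Witt index~$1$. To our
knowledge, the problem was open even for $\SL_2\bigl(\ZZ[\sqrt2]\bigr)$.
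\end{rem}

\subsection{Diophantine subsets}\label{SetSubsec}

\begin{defn}
A subset of $\Gamma^n$ is \emph{Diophantine} if it is the projection of the set of
solutions in $\Gamma^{n+k}$ of a finite system of equations. (Inequations are not
allowed.)
\end{defn}

Diophantine subsets of a lattice are recursively enumerable. The converse is the
analogue of Matiyasevich's Theorem:

\begin{thm}\label{SetThm}
Let\/ $\Gamma$ be a nonuniform lattice of higher rank with trivial center. A subset
of\/~$\Gamma^n$ is Diophantine if and only if it is recursively enumerable.
\end{thm}

\begin{eg}
Every finitely generated subgroup of~$\Gamma$ is Diophantine. So are the set of
commutators of prime powers of two given elements, the complement of $\{1\}$, and
the graph of every endomorphism of~$\Gamma$.
\end{eg}

\begin{cor}\label{UnivCor}
For\/ $\Gamma$ as in Theorem~\ref{SetThm}, the universal theory of\/~$\Gamma$ (in the
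language of groups, with no constants) is undecidable.
\end{cor}

\begin{rem}\label{SetRem} \
\begin{enumerate}
\item N.\,Avni and C.\,Meiri \cite{AM} proved that centerless nonuniform lattices
of higher rank are bi-interpretable with the ring~$\ZZ$. Thus, recursively
enumerable sets were known to be definable by first-order formulas, and the full
first-order theory was known to be undecidable. Theorem~\ref{SetThm} removes all
universal quantifiers and negations from the formulas.
\item\label{SetRem-KP} The proof uses the recent theorem that $\ZZ$ is Diophantine
in the ring of integers of every number field (see~\ref{NTThm}). This cannot be
avoided, because Theorem~\ref{SetThm} implies that theorem.
\item Our method needs a cusp, so it says nothing about cocompact lattices.
\end{enumerate}
\end{rem}

\subsection{Simple algebraic $\QQ$-groups}\label{QSubsec}

\begin{defn}\label{CopyDefn}
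A \emph{copy of\/~$\ZZ$} in~$\Gamma$ is a Diophantine set $D\subset\Gamma^r$,
together with a surjection $D\to\ZZ$, such that the graphs of addition and
multiplication pull back to Diophantine subsets of~$D^3$. Given a copy of~$\ZZ$,
we call a subset of $\Gamma^k\times\ZZ^l$ \emph{Diophantine} if its pullback to
$\Gamma^k\times D^l$ is Diophantine. A map from a subset of~$\Gamma^k$ to~$\QQ^l$
is \emph{readable} if its graph is Diophantine. (Rational numbers are represented
by pairs of integers.)
\end{defn}

Here is the main result.

\begin{thm}\label{MainThm}
Let\/ $\aG$ be an isotropic, adjoint, $\QQ$-simple group of real rank $\ge2$, and
let\/ $\Gamma$ be an arithmetic subgroup of\/ $\aG(\QQ)$. Then\/ $\Gamma$ has a copy
of\/~$\ZZ$ for which the matrix entries of\/ $\Ad\gamma$ are readable functions
of~$\gamma\in\Gamma$.
\end{thm}

The main difficulty is in $\QQ$-rank one, where the hypothesis on the real rank
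has to be turned into something that can appear in an equation. All we need from it
is an element of infinite order in a Levi subgroup (see~\ref{UnitLem}), which we get from
a theorem of V.\,Chernousov, L.\,Lifschitz and D.\,W.\,Morris, that higher real
rank is always carried by a small quasisplit subgroup.

\begin{thm}[{\cite{CLM}}]\label{CLMThm}
For\/ $\aG$ as in Theorem~\ref{MainThm}, some $\QQ$-subgroup of\/~$\aG$ is isogenous
to one of the following:
\begin{enumerate}
\item[(i)] $\mathbf{SL}_3$;
\item[(ii)] the quasisplit group\/ $\mathbf{SU}_3$ of a real quadratic field~$E$;
\item[(iii)] $\res{K/\QQ}\mathbf{SU}_3$, for the quasisplit group\/ $\mathbf{SU}_3$
of a quadratic extension~$E$ of an imaginary quadratic field~$K$; or
\item[(iv)] $\res{E/\QQ}\mathbf{SL}_2$, where the number field~$E$ is neither\/
$\QQ$ nor imaginary quadratic.
\end{enumerate}
\end{thm}

In (ii), (iii) and~(iv), the field~$E$ has a unit of infinite order, and this unit
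normalizes a cusp of~$\Gamma$. The following example shows what we do with it.

\begin{eg}\label{HilbertEg}
Let $\theta$ be a unit of infinite order in~$\ints_E$, and let
$x,y\in\ints_E$, with $y\ne0$. The matrix
\[
\begin{bmatrix}1&0\\x&1\end{bmatrix}
\begin{bmatrix}\theta^{-n}&0\\0&\theta^{n}\end{bmatrix}
\]
fixes the cusp $y\in\mathbb{P}^1(E)$ if and only if $x=(1-\theta^{2n})/y$. Fixing a
cusp can be expressed by equations in $\SL_2(\ints_E)$, and every nonzero~$y$
divides $1-\theta^{2n}$, for some $n\ge1$. So equations can compute reciprocals,
up to a common factor. The identity $1/y-1/(y+1)=1/(y+y^2)$ then provides
squares, and hence products. The same device locates the cusp $g\cdot\infty$, for
an arbitrary element~$g$ of the lattice, and this is how the entries of~$g$ are
read.
\end{eg}

\begin{rem}
Raising a unit to a power that is congruent to~$1$ modulo given denominators is a
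device from the Congruence Subgroup Problem \cite{Serre,Venky}. The identity in
Example~\ref{HilbertEg} is a case of Hua's identity \cite{Hua}. We do not use
bounded generation.
\end{rem}

\subsection*{Outline of the paper}
Section~\ref{justify} derives the other statements of the introduction from
Theorem~\ref{MainThm}, and Section~\ref{PrelimSect} contains preliminaries.
Section~\ref{CuspSect} reduces Theorem~\ref{MainThm} to a statement about a single
parabolic subgroup. That statement is proved in \S\ref{NonabSect} when the relative
root system is not of type~$A_1$, and in \S\ref{A1Sect} when it is.

\section{Justification of the introduction}\label{justify}

Theorem~\ref{MainThm} is the combination of Proposition~\ref{CuspProp} with
Corollaries \ref{NonabCor} and~\ref{A1Cor}. We work back from it to the two
earlier subsections.

\subsection*{Justification of \S\ref{SetSubsec}}
A nonuniform lattice of higher rank with trivial center embeds in the adjoint
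group. By the Margulis Arithmeticity Theorem \cite[Ch.~IX]{Margulis}, it is one of
the groups~$\Gamma$ in Theorem~\ref{MainThm}. If $X\subset\Gamma^n$ is recursively
enumerable, then so is the corresponding set of tuples of matrices. That set is
Diophantine (see~\ref{NTThm}), and the entries are readable, so $X$ is
Diophantine. This proves Theorem~\ref{SetThm}.

For Corollary~\ref{UnivCor}, recall that $\Gamma$ is finitely presented, and that its
finite subgroups have bounded order. An endomorphism of~$\Gamma$ either has finite
image or is injective, by the Normal Subgroups Theorem \cite[Ch.~IV]{Margulis}, and
an injective endomorphism is onto \cite{Prasad}. Hence, there is $\gamma_0\in\Gamma$,
such that an endomorphism~$\varphi$ is an automorphism if and only if
$\varphi(\gamma_0)\ne1$. (Take a suitable power of an element of infinite order.)
Given a system of equations, write its constants as words in the generators, and
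replace the generators by new variables. Add the relations of~$\Gamma$ and the
inequation $\gamma_0\ne1$, both written in the new variables. The resulting
existential sentence has no constants, and it is true if and only if the given
system has a solution. Now apply Theorem~\ref{H10Thm}, which is proved below.

For Remark~\ref{SetRem}(\ref{SetRem-KP}), let $K$ be a number field, and let $\Gamma$
be a torsion-free principal congruence subgroup of $\SL_3(\ints_K)$, of level
$k\in\ZZ$. The elementary matrices $e_{12}(kn)$, $n\in\ZZ$, form a recursively
enumerable set. Equations that define it in~$\Gamma$ are polynomial equations
over~$\ints_K$, and they define~$\ZZ$.

\subsection*{Justification of \S\ref{EqSubsec}}
If a group has a copy of~$\ZZ$, then polynomial equations over~$\ZZ$ can be translated
effectively into systems of equations over the group, so its Diophantine problem is
undecidable \cite{Matiyasevich}. This proves Theorem~\ref{H10Thm} when the center is
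trivial. In general, the quotient of~$\Gamma$ by its center is a lattice in the adjoint
group. An equation $w=1$ over the quotient is equivalent to the system over~$\Gamma$
which says that $w$ commutes with each generator. So the problem is undecidable
for~$\Gamma$ as well.

Because of Fact~\ref{DahmaniFact}, it only remains to prove Corollary~\ref{ClassifyCor}
when $G$ has real rank one and the unipotent radical~$U$ of a minimal parabolic
subgroup is not abelian. We may assume $G$ is adjoint, and that $\Gamma\cap U$ is a
lattice in~$U$ \cite[Ch.~XIII]{Raghunathan}. Lemmas \ref{SL2Lem} and~\ref{FaithLem}
hold with $\RR$ in place of~$\QQ$. The proofs of Lemma~\ref{ParabLem} and
Proposition~\ref{NonabProp} use only these two lemmas and the fact that
$\Gamma\cap U$ is a lattice, so they provide a copy of~$\ZZ$ in~$\Gamma$.

\section{Preliminaries}\label{PrelimSect}

From now on, $\aG$ and~$\Gamma$ are as in Theorem~\ref{MainThm}. We use standard facts
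about arithmetic groups \cite{PR}: $\Gamma$ is finitely generated, is Zariski dense
in~$\aG$, and is commensurated by $\aG(\QQ)$; and its intersection with a unipotent
$\QQ$-subgroup is finitely generated and Zariski dense in that subgroup.

\begin{notation}\label{MainNot} \
\begin{itemize}
\item $\fg$ is the Lie algebra of~$\aG$ (a simple Lie algebra over~$\QQ$), and
$\kappa$ is its Killing form.
\item $\aS$ is a maximal $\QQ$-split torus, $\beta$ is the highest relative root, and
$h\in\operatorname{Lie}\aS$ is its coroot.
\item $\fg=\fg_{-2}\oplus\fg_{-1}\oplus\fg_0\oplus\fg_1\oplus\fg_2$ is the decomposition
into eigenspaces of $\ad h$. Thus, $\fg_{\pm2}$ are the root spaces of~$\pm\beta$, and
$\fg_1=0$ if and only if the relative root system is of type~$A_1$.
\item $\aP_\beta=\aL_\beta\aU_\beta$ is the parabolic subgroup with Lie algebra
$\fg_0\oplus\fg_1\oplus\fg_2$, and $\aZ=\exp\fg_2$.
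\item For any proper parabolic $\QQ$-subgroup $\aP=\aL\aU$, we write
$\aP^-=\aL\aU^-$ for the opposite subgroup, $\fu$ for the Lie algebra of~$\aU$, and
$u\mapsto\overline u$ for the natural homomorphism from $\aU(\QQ)$ to
$\fv=\fu/[\fu,\fu]$.
\end{itemize}
\end{notation}

Intersections and projections of Diophantine sets are Diophantine. So is the
centralizer of any subset of~$\Gamma$, because it is the centralizer of a finite subset.

\begin{lem}\label{UnionLem}
A finite union of Diophantine sets is Diophantine.
\end{lem}

\begin{proof}
If $y\in\Gamma$ is nontrivial, then its conjugates generate a Zariski-dense subgroup,
since $\aG$ is adjoint and $\QQ$-simple. So the equations
$[x,\gamma y\gamma^{-1}]=1$, for all $\gamma\in\Gamma$, hold if and only if $x=1$ or
$y=1$. By Noetherianity, finitely many~$\gamma$ suffice. Apply this to each pair that
consists of one equation from each of two systems.
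\end{proof}

\begin{lem}\label{SL2Lem}
For each nonzero $y\in\fg_2$, there is a unique $y^*\in\fg_{-2}$ with $[y,y^*]=h$. The maps\/
$\ad y\colon\fg_{-1}\to\fg_1$ and $(\ad y)^2\colon\fg_{-2}\to\fg_2$ are bijective. The
same statements hold with the signs of the degrees reversed. In particular,
$y\mapsto y^*$ is injective.
\end{lem}

\begin{proof}
By the Jacobson--Morozov Lemma, $y$ belongs to an $\mathfrak{sl}_2$-triple
$(y,h',y^*)$ over~$\QQ$, with $y^*\in\fg_{-2}$ and with $h'$ centralized by~$\aS$. Since
$h'$ is tangent to a $\QQ$-split torus that centralizes~$\aS$, it lies in
$\operatorname{Lie}\aS$. For $s\in\operatorname{Lie}\aS$, we have
$\kappa(h',s)=\beta(s)\,\kappa(y,y^*)$. Hence, $h'$ is proportional to~$h$, and
$\beta(h')=2$ implies $h'=h$. The rest is the representation theory
of~$\mathfrak{sl}_2$.
\end{proof}

\begin{cor}\label{NondegCor}
If $\fg_1\ne0$, and $f$ is a nonzero linear functional on~$\fg_2$, then the form
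$f\bigl([a,a']\bigr)$ on~$\fg_1$ is nondegenerate. Hence, $\aZ$ is both the center and
the commutator subgroup of\/~$\aU_\beta$.
\end{cor}

\begin{proof}
Write $f=\kappa(x,\cdot)$, with $x\in\fg_{-2}$. Then
$f\bigl([a,a']\bigr)=\kappa\bigl([x,a],a'\bigr)$, and $\ad x\colon\fg_1\to\fg_{-1}$ is
bijective.
\end{proof}

\begin{lem}\label{FaithLem}
For every proper parabolic $\QQ$-subgroup\/ $\aP=\aL\aU$, the group\/ $\aL(\QQ)$ acts
faithfully on~$\fv$.
\end{lem}

\begin{proof}
An $\aL$-invariant complement of $[\fu,\fu]$ generates~$\fu$. So an element that is
trivial on~$\fv$ is trivial on~$\fu$, and on its dual~$\fu^-$. These two subalgebras
generate an ideal, which must be~$\fg$.
\end{proof}

\begin{lem}\label{ParabLem}
Let\/ $\aP=\aL\aU$ be a proper parabolic $\QQ$-subgroup, such that either\/ $\aU$ is
abelian or\/ $\aP=\aP_\beta$. Then the intersections of\/~$\Gamma$ with\/ $\aU$, the center
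of\/~$\aU$, $\aP$, $\aU^-$, $\aP^-$, and\/~$\aL$ are Diophantine.
\end{lem}

\begin{proof}
Let $u_1,\ldots,u_k$ generate $\Gamma\cap\aU$, and let $g\in\Gamma$. Since $\aP$ is the
normalizer of~$\aU$, we have $g\in\aP$ if and only if $gu_ig^{-1}\in\aU$ for all~$i$. If
$g$ commutes with every~$u_i$, then $g\in\aP$, and its Levi component is trivial
(see~\ref{FaithLem}). So the centralizer of the~$u_i$ is the intersection of~$\Gamma$ with
the center of~$\aU$. This deals with~$\aU$ if it is abelian. Otherwise, the center is
$\aZ=[\aU,\aU]$, and the same argument shows that $g\in\aU$ if and only if
$[g,u_i]\in\aZ$ for all~$i$. Thus, $\Gamma\cap\aU$ is Diophantine, so $\Gamma\cap\aP$ is
too. The opposite groups are treated in the same way, and $\aL=\aP\cap\aP^-$.
\end{proof}

\begin{defn}
An element $m\in\Gamma$ is \emph{neat} if no eigenvalue of $\Ad m$ is a nontrivial root of
unity. Every element has a neat positive power. If $m$ is neat and $n\ge1$, then
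$1+m+\cdots+m^{n-1}$ is invertible on~$\fg$, so $m$ and~$m^n$ have the same fixed vectors.
\end{defn}

\begin{lem}\label{UnitLem}
If\/ $\aG$ has\/ $\QQ$-rank one, then\/ $\Gamma\cap\aL_\beta$ has an element of infinite order.
\end{lem}

\begin{proof}
Let $\aH$ be the subgroup provided by Theorem~\ref{CLMThm}. It has $\QQ$-rank one, so it is
of type (ii), (iii) or~(iv). A maximal $\QQ$-torus of a Borel subgroup of~$\aH$ is isogenous
to $\res{E/\QQ}\mathbb{G}_m$, and it contains a maximal $\QQ$-split torus of~$\aG$. After
conjugating~$\aH$ by an element of $\aG(\QQ)$, we may assume this torus contains~$\aS$, so it
lies in~$\aL_\beta$. By Dirichlet's Unit Theorem, its arithmetic subgroups have elements of
infinite order.
\end{proof}

We need two theorems from number theory.

\begin{thm}\label{NTThm} \
\begin{enumerate}
\item \textup{(Davis--Putnam--Robinson--Matiyasevich \cite{Matiyasevich})} Every recursively
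enumerable subset of\/~$\ZZ^l$ is Diophantine over the ring\/~$\ZZ$. Hence, it is Diophantine
for any copy of\/~$\ZZ$ in\/~$\Gamma$.
\item\label{NTThm-KP} \textup{(Koymans--Pagano \cite{KP}, Alp\"oge--Bhargava--Ho--Shnidman
\cite{ABHS})} For every number field~$K$, the subset\/~$\ZZ$ of~$\ints_K$ is Diophantine over
the ring~$\ints_K$.
\end{enumerate}
\end{thm}

Part~(\ref{NTThm-KP}) extends to any order~$R$ of~$K$. Indeed, $k\ints_K$ is a finitely generated
ideal of~$R$, for some $k\ge1$, so it is Diophantine over~$R$; and a variable that ranges
over~$\ints_K$ can be replaced by $1/k$ times a variable that ranges over this ideal.

The next result uses the ring of scalars of a bilinear map, a construction that is due to
A.\,Myasnikov \cite{Myasnikov}, and was applied to Diophantine problems in~\cite{GMO}.

\begin{prop}\label{ScalarProp}
Let
\begin{itemize}
\item $A$ and~$C$ be nonzero free abelian groups of finite rank, each of which is a quotient of a
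Diophantine subgroup of\/~$\Gamma$ by a Diophantine normal subgroup,
\item $b\colon A\times A\to C$ be a nondegenerate bilinear map, either symmetric or alternating,
whose image spans $C\otimes\QQ$, and whose graph pulls back to a Diophantine subset
of\/~$\Gamma^3$, and
\item $R$ be the set of all $\varphi\in\End A$ for which there is $\chi\in\End(C\otimes\QQ)$ with
\[ b(\varphi a,a')=b(a,\varphi a')=\chi\,b(a,a') \qquad\text{for all $a,a'\in A$.} \]
\end{itemize}
Then $R$ is a commutative ring. If $R\otimes\QQ$ is a field, then\/ $\Gamma$ has a copy of\/~$\ZZ$ for
which the coordinates on $A$ and on~$C$ are readable.
\end{prop}

\begin{proof}
It is clear that $R$ is a ring. It is commutative because $b$ is nondegenerate and
\[ b(\varphi\varphi'a,a')=\chi\,b(a,\varphi'a')=b(\varphi a,\varphi'a')=b(\varphi'\varphi a,a'). \]

Fix a basis $a_1,\ldots,a_n$ of~$A$, and represent $\varphi\in\End A$ by the tuple
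$(\varphi a_1,\ldots,\varphi a_n)$. We have $\varphi\in R$ if and only if
$b(\varphi a_i,a_j)=b(a_i,\varphi a_j)$ for all $i,j$, and each integral linear relation among the
elements $b(a_i,a_j)$ also holds among the elements $b(\varphi a_i,a_j)$. The relations are finitely
generated, so these conditions are Diophantine. For $\varphi\in R$, we have
\[ a'=\varphi a \iff b(a',a_j)=b(a,\varphi a_j)\text{ for all~$j$}. \]
Thus, the action of~$R$ on~$A$ is Diophantine. Therefore, addition and multiplication in~$R$ are
Diophantine.

Now suppose $R$ is an order in a number field. Then $\ZZ$ is Diophantine over~$R$, so the tuples that
represent the elements of~$\ZZ$ form a copy of~$\ZZ$ in~$\Gamma$. The relation $a=\sum n_ia_i$ is
Diophantine, so the coordinates on~$A$ are readable. Finally, there is $k\ge1$, such that for each
$c\in C$ we can write $kc=\sum_jb(a'_j,a_j)$, with $a'_j\in A$; and the coordinates of~$c$ can be
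computed from the coordinates of the~$a'_j$.
\end{proof}

\section{From a cusp to the whole group}\label{CuspSect}

\begin{defn}
Given a copy of~$\ZZ$ in~$\Gamma$, call a proper parabolic $\QQ$-subgroup $\aP=\aL\aU$ \emph{good} if
\begin{enumerate}
\item[(a)] either $\aU$ is abelian or $\aP=\aP_\beta$,
\item[(b)] the map $\Gamma\cap\aU\to\fv$, $u\mapsto\overline u$, is readable, and
\item[(c)] $\Gamma\cap\aL$ has an element of infinite order.
\end{enumerate}
\end{defn}

\begin{prop}\label{CuspProp}
If\/ $\aG$ has a good parabolic subgroup, then the matrix entries of\/ $\Ad\gamma$ are readable.
\end{prop}

\begin{proof}
Fix a nontrivial neat element~$m$ of $\Gamma\cap\aL$. Let $\Omega=\aU\aP^-$, which is Zariski open
in~$\aG$. For $g=up\in\Omega$, with $u\in\aU$ and $p\in\aP^-$, put
\[ F(g)=(1-m)\,\overline u . \]
This is a regular map on~$\Omega$ that is defined over~$\QQ$. It is not constant (see~\ref{FaithLem}).

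\step1{There is a Diophantine set $\mathcal R\subset\Gamma\times\fv$, such that, for
$g\in\Gamma\cap\Omega$, we have $(g,z)\in\mathcal R$ if and only if $z=F(g)$.}
Let $\mathcal R$ consist of the pairs $(g,z)$ for which there exist $n\ge1$, $t\in\Gamma\cap\aL$, and
$v\in\Gamma\cap\aU$, such that
\begin{equation}\label{REq}
t=m^n,\qquad g^{-1}vtg\in\aP^-,\qquad \overline v=(1+m+\cdots+m^{n-1})\,z .
\end{equation}
By Lemma~\ref{FaithLem}, the first condition says that $\overline{tu_it^{-1}}=m^n\overline{u_i}$, for
each of the generators~$u_i$ of $\Gamma\cap\aU$. So the first and third conditions are recursive
relations among~$n$, $z$, and readable quantities. The second is Diophantine (see~\ref{ParabLem}).
Hence, $\mathcal R$ is Diophantine.

Let $g=up\in\Gamma\cap\Omega$. If \eqref{REq} holds, then $u^{-1}vtu$ belongs to
$\aP\cap\aP^-=\aL$, so it is equal to its Levi component~$t$. Thus $v=utu^{-1}t^{-1}$, and
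$\overline v=(1-m^n)\overline u$. Since $m$ is neat, this implies $z=F(g)$. Conversely, $u$
commensurates~$\Gamma$, so $um^nu^{-1}\in\Gamma$ for some $n\ge1$. Then \eqref{REq} holds with
$v=um^nu^{-1}m^{-n}$ and $z=F(g)$.

\step2{There are finitely many pairs $(\gamma_i,\gamma_i')\in\Gamma\times\Gamma$, such that, for any
$g\ne c$ in\/~$\aG(\overline\QQ)$, there is some~$i$ for which $\gamma_ig\gamma_i'$ and
$\gamma_ic\gamma_i'$ are in\/~$\Omega$, and $F$ takes different values on them.}
For each pair $(\gamma,\gamma')$, the stated condition defines a Zariski-open subset of
$\aG\times\aG$. By Noetherianity, it suffices to show that these sets cover the complement of the
diagonal. If $(g,c)$ is in none of them, then, because $\Gamma$ is Zariski dense, $c^{-1}g$ belongs to
\[ N=\{\,x\in\aG(\overline\QQ)\mid F(axa')=F(aa')\text{ as rational functions of $(a,a')$}\,\}. \]
This is a Galois-invariant normal subgroup, and it is proper, since $F$ is not constant. Therefore
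$N$ is trivial, so $g=c$.

\step3{Completion of the proof.}
Let $g\in\Gamma$, and let $c$ be a rational matrix. By Steps 1 and~2, we have $c=\Ad g$ if and only
if $c\in\Ad\Gamma$ and (identifying $c$ with an element of~$\Gamma$), for each~$i$, either
\begin{itemize}
\item $\gamma_ic\gamma_i'\notin\Omega$, or
\item $\gamma_ic\gamma_i'\in\Omega$ and
$\bigl(\gamma_ig\gamma_i',F(\gamma_ic\gamma_i')\bigr)\in\mathcal R$.
\end{itemize}
The set $\Ad\Gamma$ is recursively enumerable, membership in~$\Omega$ is decidable, and $F$ is
computable. So this relation between $g$ and~$c$ is Diophantine (see \ref{UnionLem}
and~\ref{NTThm}).
\end{proof}

\section{Groups not of relative type $A_1$}\label{NonabSect}

In this section, we assume $\fg_1\ne0$.

\begin{prop}\label{NonabProp}
The group\/ $\Gamma$ has a copy of\/~$\ZZ$ for which the natural maps\/
$\Gamma\cap\aU_\beta\to\fg_1$ and\/ $\log\colon\Gamma\cap\aZ\to\fg_2$ are readable.
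\end{prop}

\begin{proof}
Let $C=\Gamma\cap\aZ$ and $A=(\Gamma\cap\aU_\beta)/C$. These are lattices in $\fg_2$ and~$\fg_1$,
and the commutator induces the Lie bracket $b\colon A\times A\to C$. By Corollary~\ref{NondegCor}
and Lemma~\ref{ParabLem}, Proposition~\ref{ScalarProp} applies, so we need only show that
$R\otimes\QQ$ is a field. Let $\varphi\in R$, and let $\chi$ be the corresponding endomorphism
of~$\fg_2$. If $\chi$ is not invertible, then $f\circ\chi=0$, for some nonzero linear
functional~$f$. Hence $f\bigl([\varphi a,a']\bigr)=0$ for all $a$ and~$a'$, so $\varphi=0$
(see~\ref{NondegCor}). Since $\varphi\mapsto\chi$ is a ring homomorphism, we conclude that $R$ has
no zero divisors.
\end{proof}

\begin{cor}\label{NonabCor}
If the relative root system is not of type~$A_1$, then\/ $\aG$ has a good parabolic subgroup.
\end{cor}

\begin{proof}
We use the copy of~$\ZZ$ from Proposition~\ref{NonabProp}.

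\case1{Assume the relative root system is not of type~$A_2$.}
We claim $\aP_\beta$ is good. Only (c) has to be verified. In $\QQ$-rank one, it is
Lemma~\ref{UnitLem}. In higher $\QQ$-rank, the extended Dynkin diagram shows that some simple root
is orthogonal to~$\beta$, so $\Gamma\cap\aL_\beta$ has nontrivial unipotent elements.

\case2{Assume the relative root system is of type~$A_2$.}
Write $\beta=\alpha_1+\alpha_2$, where $\alpha_1$ and~$\alpha_2$ are the simple roots. Let
$\aP=\aL\aU$ be the maximal parabolic subgroup whose unipotent radical has the roots $\alpha_1$
and~$\beta$. Then $\aU$ is abelian, and $\aL$ contains the root group of~$\alpha_2$, so (a) and~(c)
hold.

The root group~$\mathbf V$ of~$\alpha_1$ is the intersection of~$\aU$ with the abelian unipotent
radical whose roots are $\alpha_1$ and~$-\alpha_2$. So $\Gamma\cap\mathbf V$ is Diophantine
(see~\ref{ParabLem}). There is $k\ge1$, such that each $u\in\Gamma\cap\aU$ satisfies $u^k=vz$, for
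some $v\in\Gamma\cap\mathbf V$ and $z\in\Gamma\cap\aZ$. Since $\log v\in\fg_1$ and $\log z\in\fg_2$
are readable, (b) holds.
\end{proof}

\section{Groups of relative type $A_1$}\label{A1Sect}

Here the commutators of~$\aU_\beta$ are trivial, and multiplication has to come from the
interaction of two opposite cusps.

\begin{assumps} \
\begin{itemize}
\item $\fg_1=0$, so $\aG$ has $\QQ$-rank one.
\item $\aP=\aL\aU$ is~$\aP_\beta$, so $\aU$ is abelian.
\item $\Lambda=\log(\Gamma\cap\aU)$ and $\Lambda^-=\log(\Gamma\cap\aU^-)$. These are lattices in
$\fg_2$ and~$\fg_{-2}$, and we identify them with Diophantine subgroups of~$\Gamma$.
\item $e$ is a primitive element of~$\Lambda$.
\item For $y,y'\in\fg_2$, we put $y\circ y'=-\frac12\bigl[y,[y',e^*]\bigr]$, and $y^2=y\circ y$.
\end{itemize}
\end{assumps}

The product $\circ$ is commutative, because $\fg_2$ is abelian, and $e$ is its identity element.
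By Lemma~\ref{SL2Lem}, we have $y^2\ne0$ whenever $y\ne0$.

Let $\aG(\QQ)$ act on parabolic subgroups by conjugation. For nonzero $y\in\fg_2$, the triple
$(y,h,y^*)$ defines a homomorphism $\mathbf{SL}_2\to\aG$. Let $w$ be the image of
$\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]$. It interchanges $\aP$ and~$\aP^-$, and
a calculation in $\SL_2$ shows
\begin{equation}\label{SL2Eq}
\exp(y)=\exp(y^*)\,w\,\exp(y^*),\qquad\text{so}\qquad \exp(y)\cdot\aP^-=\exp(y^*)\cdot\aP .
\end{equation}

The following is Hua's identity, in the form it takes for Jordan division algebras. We include a
proof.

\begin{lem}\label{HuaLem}
If $y\in\fg_2$ is neither $0$ nor~$-e$, then $y+y^2\ne0$, and
\[ y^*-(y+e)^*=(y+y^2)^* . \]
\end{lem}

\begin{proof}
Each nonzero $x\in\fg_{-2}$ is a lowest weight vector of a $3$-dimensional representation of the
triple $(y,h,y^*)$, so $(\Ad w)x=\frac12(\ad y)^2x$. Hence
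\[ (\Ad w)(y^*+e^*)=-y-y^2 . \]
This is nonzero, because $y^*\ne(-e)^*=-e^*$. Now, by \eqref{SL2Eq},
\begin{align*}
\exp\bigl((y+e)^*\bigr)\cdot\aP
&=\exp(y)\exp(e)\cdot\aP^-
=\exp(y^*)\,w\,\exp(y^*+e^*)\cdot\aP\\
&=\exp(y^*)\exp(-y-y^2)\cdot\aP^-
=\exp\bigl(y^*-(y+y^2)^*\bigr)\cdot\aP .
\end{align*}
Since $\aU^-\cap\aP$ is trivial, the conclusion follows.
\end{proof}

\begin{lem}\label{LinkLem}
There is a Diophantine relation among $y\in\Lambda$, $t\in\Gamma\cap\aL$, and $x\in\Lambda^-$ that,
for $y\ne0$, is equivalent to $x=(1-t)\,y^*$.
\end{lem}

\begin{proof}
Take the relation $\exp(-y)\exp(x)\,t\,\exp(y)\in\aP^-$. It says that $\exp(x)\,t$ fixes
$\exp(y)\cdot\aP^-=\exp(y^*)\cdot\aP$, which means $x+ty^*=y^*$.
\end{proof}

To recover $y^*$ from this relation, we must ensure that $1-t$ is injective on enough of~$\fg_{-2}$,
without using an inequation. The next two lemmas accomplish this.

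\begin{lem}\label{NoFixLem}
No nonzero vector of~$\fg_{-2}$ is fixed by all the neat elements of\/ $\Gamma\cap\aL$.
\end{lem}

\begin{proof}
Let $W$ be the space of such vectors. If $m\in\Gamma\cap\aL$ is neat and $l\in\aL(\QQ)$, then some
power of $lml^{-1}$ is a neat element of $\Gamma\cap\aL$ that has the same fixed vectors as
$lml^{-1}$. So $W$ is invariant under $\aL(\QQ)$, and therefore under~$\fg_0$. Lemmas
\ref{FaithLem} and~\ref{UnitLem} imply $W\ne\fg_{-2}$, so some nonzero $y\in\fg_2$ is orthogonal
to~$W$. For $x\in W$ and $z\in\fg_0$, we have
$\kappa\bigl([y,x],z\bigr)=\kappa\bigl(y,[x,z]\bigr)=0$. Hence $[y,x]=0$, so $x=0$
(see~\ref{SL2Lem}).
\end{proof}

\begin{notation}\label{TNot}
Let $m$ be a neat element of $\Gamma\cap\aL$, and let $T$ be the center of the centralizer of~$m$ in
$\Gamma\cap\aL$. This is a Diophantine, abelian subgroup that contains~$m$. It is finitely generated,
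being an abelian group of integral matrices. Its elements are semisimple, because $\aL/\aS$ is
anisotropic. So $\fg_{-2}$ is a direct sum of $T$-isotypic components~$V$. Each~$V$ is a vector space
over a number field~$E_V$, and $T$ acts on it by a homomorphism $\chi_V\colon T\to E_V^\times$. Let
$\pi_V\colon\fg_{-2}\to V$ be the projection.
\end{notation}

The proof of the next lemma imitates the classical description of the nonzero integers as the
divisors of the numbers $(2a-1)(3b-1)$.

\begin{lem}\label{NonzeroLem}
If $\chi_V(m)\ne1$, then there is a Diophantine subset $T_V$ of~$T$, such that
\begin{enumerate}
\item $\chi_V(t)\ne1$ for all $t\in T_V$, and
\item $m^n\in T_V$ for all $n\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $m$ is neat, $\chi_V(m)$ has infinite order. Let $\Lambda_V=\Lambda^-\cap V$, and choose
\begin{itemize}
\item a nonzero $v_0\in\Lambda_V$,
\item a prime~$p$, such that $v_0\notin p\,\pi_V(\Lambda^-)$,
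\item $r\ge1$, such that $m^r$ is trivial on $\Lambda_V/p\Lambda_V$, and
\item a prime $\ell\nmid pr$, such that $\chi_V(m)$ is not an $\ell$th power in the finitely generated
group $\chi_V(T)$.
\end{itemize}
Let $T_V$ be the set of all $t\in T$ for which there exist $s\in T$ and $v,v'\in\Lambda^-$ with
\begin{equation}\label{CertEq}
(t-1)\,v'=(ms^\ell-1)(v_0+pv).
\end{equation}
Each side is a commutator in~$\Gamma$, so $T_V$ is Diophantine.

Apply $\pi_V$ to \eqref{CertEq}. The choices of $\ell$ and~$p$ imply $\chi_V(ms^\ell)\ne1$ and
$v_0+p\,\pi_V(v)\ne0$. So the right-hand side becomes nonzero, and this proves~(1).

For (2), note that $m^n-1$ is injective on~$\Lambda_V$. Hence,
$p^jd\,\Lambda_V\subset(m^n-1)\Lambda_V$, for some $j\ge0$ and some~$d$ that is prime to~$p$. Choose
integers $a$ and~$c$, such that $1+\ell a$ is divisible by~$rp^j$, and $1+pc$ is divisible by~$d$. Let
$s=m^a$ and $v=cv_0$. Then $ms^\ell$ is trivial on $\Lambda_V/p^j\Lambda_V$, and
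$v_0+pv\in d\Lambda_V$. So the right-hand side of \eqref{CertEq} is in $p^jd\,\Lambda_V$, and the
equation can be solved for~$v'$ when $t=m^n$.
\end{proof}

\begin{prop}\label{InvProp}
There is a Diophantine relation among $y_1,y_2,y_3\in\Lambda$ that, when all three are nonzero, is
equivalent to $y_1^*-y_2^*=y_3^*$.
\end{prop}

\begin{proof}
In Notation~\ref{TNot}, the fixed space of~$m$ is the intersection of the kernels of the
projections~$\pi_V$ with $\chi_V(m)\ne1$. So Lemma~\ref{NoFixLem} provides finitely many pairs $(m,V)$,
with $\chi_V(m)\ne1$, such that the kernels of the corresponding projections have trivial
intersection. We require, for each of these pairs, that there exist $t\in T_V$ and
$x_1,x_2,x_3\in\Lambda^-$, such that
\[ x_i=(1-t)\,y_i^*\quad(i=1,2,3)\qquad\text{and}\qquad x_1-x_2=x_3 . \]
By Lemmas \ref{LinkLem} and~\ref{NonzeroLem}, this is expressed by a Diophantine relation.

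Let $\xi=y_1^*-y_2^*-y_3^*$. If the relation holds, then $\bigl(1-\chi_V(t)\bigr)\pi_V(\xi)=0$, so
$\pi_V(\xi)=0$, for each of the pairs. Hence $\xi=0$. Conversely, suppose $\xi=0$. Choose $N\ge1$ with
$Ny_i^*\in\Lambda^-$ for each~$i$, and let $t$ be a positive power of~$m$ that is trivial on
$\Lambda^-/N\Lambda^-$. Then $t\in T_V$, and $x_i=(1-t)y_i^*$ is in~$\Lambda^-$.
\end{proof}

\begin{cor}\label{A1Cor}
If the relative root system is of type~$A_1$, then\/ $\Gamma$ has a copy of\/~$\ZZ$ for which\/ $\aP_\beta$ is
good.
\end{cor}

\begin{proof}
Choose a positive multiple~$k$ of~$3$, such that $A=k\Lambda$ satisfies $A\circ A\subset3\Lambda$. Both
$A$ and~$3\Lambda$ are Diophantine.

\step1{The product $A\times A\to\Lambda$ is Diophantine.}
For $y\in A$ and $z\in3\Lambda$, let
\[ y_1=e+y,\qquad y_2=2e+y,\qquad y_3=2e+3y+z . \]
These are nonzero, because they are not in~$3\Lambda$. We have $y_2=y_1+e$ and
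$y_1+y_1^2=2e+3y+y^2$. So Lemma~\ref{HuaLem} implies that $z=y^2$ if and only if $y_1^*-y_2^*=y_3^*$.
Thus, squaring is Diophantine on~$A$ (see~\ref{InvProp}), and the product is determined by
$2\,y\circ y'=(y+y')^2-y^2-y'^2$.

\step2{The ring of scalars.}
The product has an identity element, so it is nondegenerate and its image spans~$\fg_2$. Hence,
Proposition~\ref{ScalarProp} applies, with $C=\Lambda$. Let $\varphi\in R\otimes\QQ$. Taking $a'=e$ in the
definition of~$R$ shows that $\chi=\varphi$ and $\varphi(y)=y\circ\varphi(e)$. In particular,
$\varphi(e)^2=\varphi^2(e)$.
\begin{itemize}
\item If $\varphi^2=0$, then $\varphi(e)^2=0$. So $\varphi(e)=0$, and $\varphi=0$.
\item If $\varphi^2=\varphi$, then $y=-\varphi(e)$ satisfies $y+y^2=0$. So $y\in\{0,-e\}$
(see~\ref{HuaLem}), and $\varphi\in\{0,1\}$.
\end{itemize}
Thus, the finite-dimensional commutative algebra $R\otimes\QQ$ is reduced and has no nontrivial
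idempotents, so it is a field. We obtain a copy of~$\ZZ$ for which the coordinates on~$\Lambda$ are
readable. This is condition~(b), and (c) is Lemma~\ref{UnitLem}.
\end{proof}

\end{document}
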